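\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CR}{\mathcal R}
\newcommand{\CD}{\mathcal D}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Coupled maps at arbitrary energy and disorder]
{Diffusion in Energy Conserving Coupled Maps\\ at Arbitrary Energy and Disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

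\begin{abstract}
We study lattices of chaotic maps which exchange a conserved energy. Bricmont and Kupiainen showed that, in dimension $d\ge2$, a small amount of energy spreads diffusively if the chaotic variables affect the exchange only weakly. For elliptic exchange we remove both smallness conditions and include $d=1$. We also replace weak convergence by a pointwise asymptotic formula with the optimal error exponent.
\end{abstract}
\maketitle

\section{Coupled Maps with a Conserved Energy}

\subsection{Diffusion from deterministic dynamics}
Put a finite amount of energy into an extended system which is otherwise at zero energy. One expects that after a time $t$ the energy fills a region of size $\sqrt t$ with a Gaussian profile, whatever its amount and initial distribution. For a deterministic system there are two obstacles to a proof. The randomness must come from the dynamics, so it is neither small nor Markovian. Also, the transport is nonlinear, so a concentrated lump of energy might hold itself together.

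Deterministic energy transport has been analysed rigorously in few models. Among them are finitely many weakly coupled geodesic flows \cite{DL11}, a harmonic chain with chaotic forcing \cite{CLO}, and the coupled maps of Bricmont and Kupiainen \cite{BK}. This paper deals with both obstacles for the last class.

\subsection{Coupled map lattices}
Each site $x\in\Z^d$ carries an energy $E(x)\ge0$ and a variable $\theta(x)$ in a circle or a torus. They evolve by
\begin{equation}\label{cml}
E_{t+1}(x)=F(x,E_t,\theta_t),\qquad \theta_{t+1}(x)=g(\theta_t(x))+\psi(x,\theta_t).
\end{equation}
Here $g$ is expanding or hyperbolic, $\psi$ is a weak local coupling, and $F$ is local and preserves $\sum_xE(x)$. If $\theta_0$ is drawn from the SRB measure, the $\theta_t(x)$ form a random environment for the energies which mixes in space and time.

Theorem 2.1 of \cite{BK} states that, almost surely, the diffusively rescaled energy profile converges weakly to a Gaussian along a geometric sequence of times. It requires $d\ge2$, a small total energy, and a linearization at $E=0$ which is close to a nonrandom kernel. The last condition excludes generic couplings, even weak ones \cite[Remark 2.4]{BK}. We prove a pointwise version of this theorem with none of the three restrictions.

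\subsection{Earlier work on the linear problem}
The linearization at $E=0$ is a random walk in a dynamic random environment. Quenched central limit theorems were obtained for weak disorder in \cite{BK09} and for classes of Markovian environments in \cite{DKL,DL09,BV}. A renewal criterion for an annealed theorem is given in \cite{ABBT}.

Local limit theorems in which the Gaussian is multiplied by a stationary random density are known for ballistic walks in i.i.d.\ environments \cite{BCR}, balanced environments \cite{DeG}, oriented percolation \cite{BBDS} and flows which are white in time \cite{DG}. The closest to our formula is \cite{DG}. There the relative error, in mean square, has exponent $1/6$ for $d=1$ and $1/(d+2)$ for $d\ge2$. Our exponents are $1/4$ and $1/2$. These papers do not cover our environments at strong disorder, so we prove the linear estimates that we need.

\section{The Result}

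\subsection{Random environment}
Let $\omega=(\omega_{t,x})_{(t,x)\in\Z^{d+1}}$ be a field of spins with values in a finite set, with law $\PP$. Of the two mixing properties assumed in \cite{BK} we use only the second. If $F_i\ge0$ depends on the spins in a finite set $A_i$, and the $A_i$ are at mutual distance at least $R$, then
\begin{equation}\label{mix}
\EE\prod_iF_i\le\prod_i\Big(\EE F_i\,\exp\big(C|A_i|e^{-c_0R}\big)\Big).
\end{equation}
We study the random dynamics
\begin{equation}\label{dyn}
E_{t+1}(y)=f_t(y,E_t,\omega).
\end{equation}

\subsection{Assumptions}
Fix any $M<\infty$ and let $B_M=\{E\ge0:\|E\|_1\le M\}$. The maps $f_t$ are measurable in $\omega$ and $C^2$ in $E\in B_M$. Put
\[
p_t(x,y)=\partial_{E(x)}f_t(y,0).
\]
The following hold uniformly in $t$, $\omega$ and $E\in B_M$, with constants which may depend on $M$.

\smallskip\noindent(i) \emph{Positivity:} $f_t(y,E)\ge0$.

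\smallskip\noindent(ii) \emph{Conservation:} $\sum_yf_t(y,E)=\sum_yE(y)$.

\smallskip\noindent(iii) \emph{Symmetry:} The law of $(f_t)_{t\in\Z}$ is invariant under the translations of $\Z^{d+1}$ and under the group $\CG$ of rotations preserving $\Z^d$. For $d=1$ we take $\CG=\{\pm1\}$.

\smallskip\noindent(iv) \emph{Locality in $E$:}
\[
|\partial_{E(x)}f_t(y,E)|\le Ce^{-c_0|x-y|},\qquad
|\partial_{E(x)}\partial_{E(z)}f_t(y,E)|\le Ce^{-c_0(|x-y|+|z-y|)}.
\]

\noindent(v) \emph{Ellipticity:} There are $\kappa>0$ and a finite $\CG$-invariant set $U$, with $U-U$ generating $\Z^d$, such that $f_t(x+u,E)\ge\kappa E(x)$ for $u\in U$.

\smallskip\noindent(vi) \emph{Locality in $\omega$:} For every $r$, $p_t(x,y)$ is within $Ce^{-c_0r}$ of a function of the spins at distance at most $r$ from $(t,x)$. If $d=1$, we ask the same of $\partial_{E(x)}f_t(y,E)$ for every $E$.

\smallskip
None of the constants has to be small.

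\subsection{Quenched diffusion}
Put
\[
G_t(x)=\Big(\frac d{2\pi Dt}\Big)^{d/2}e^{-d|x|^2/2Dt},\qquad
\gamma=\begin{cases}1/4,&d=1,\\ 1/2,&d\ge2.\end{cases}
\]

\begin{theorem}\label{main}
Let $d\ge1$ and $M<\infty$, and assume \eqref{mix} and {\rm(i)--(vi)}. There are a constant $D>0$ and a stationary field $\rho_t(x)>0$, with mean one and finite moments of all orders, both determined by $p$, with the following property. For all $\ep>0$ and $A<\infty$ there is a random time $t_*$, with finite moments of all orders, such that
\begin{equation}\label{result}
\big|E_t(x)-\rho_t(x)\,(G_t*E_0)(x)\big|\le t^{-d/2-\gamma+\ep}
\end{equation}
for all $t\ge t_*$, all $|x|\le t^A$ and all $E_0\in B_M$. In no dimension can $\gamma$ be replaced by a larger number.
\end{theorem}

\begin{corollary}\label{weak}
Almost surely, for all $E_0\in B_M$ and all bounded continuous $\varphi$, as $t\to\infty$,
\[
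\sum_x\big|E_t(x)-\|E_0\|_1\rho_t(x)G_t(x)\big|\to0,\qquad
\sum_x\varphi\Big(\frac x{\sqrt t}\Big)E_t(x)\to\|E_0\|_1\int\varphi\,G_1 .
\]
\end{corollary}

\begin{remark}
The second limit contains Theorem 2.1 of \cite{BK}. Assumptions (i)--(iv) are those of \cite{BK}, and for $d\ge2$ our (vi) follows from their weak randomness condition with a constant of any size. Their aperiodicity condition provides a set $U$ as in (v) on which the mean kernel $\bar p(u)=\EE p_0(0,u)$ is positive. For weak randomness and small energy, $\partial_{E(x)}f_t(x+u,E)\ge\bar p(u)/2$ for $u\in U$. Integrating in $E(x)$ and using (i) gives (v).

The Appendix shows that aperiodicity cannot replace (v) once either smallness condition is dropped. It also shows that for $d=1$ neither the reflection symmetry nor the last part of (vi) can be omitted.
\end{remark}

For the deterministic system we take $g,\psi$ as in \cite[Section 2.2]{BK}. Thus $g$ is a $C^{1+\alpha}$ expanding circle map or a $C^{1+\alpha}$ perturbation of a hyperbolic toral automorphism, and $\psi$ is a sufficiently small, exponentially local $C^2$ coupling.

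\begin{corollary}\label{det}
Let $F$ and $\psi$ commute with translations and with $\CG$, and let $F$ satisfy {\rm(i), (ii), (iv), (v)}. Suppose that $\partial_{E(x)}F(y,E,\theta)$ is $C^2$ in $\theta$, with $\theta(z)$-derivative bounded by $Ce^{-c_0|z-x|}$, for $E=0$ if $d\ge2$ and for all $E\in B_M$ if $d=1$. Then \eqref{result} and Corollary \ref{weak} hold for \eqref{cml}, for SRB-almost every $\theta_0$.
\end{corollary}

\begin{remark}
Let $c$ be any smooth function with values in $(0,\frac1{2d})$, and put $c_{xy}=c(E(x),E(y),\theta(x),\theta(y))$. Then
\begin{equation}\label{example}
F(x,E,\theta)=E(x)+\sum_{|y-x|=1}\big(c_{yx}E(y)-c_{xy}E(x)\big)
\end{equation}
satisfies the hypotheses for every $M$. Hence every configuration of finite energy diffuses. As in \cite{BK}, we treat neither infinite total energy nor a dependence of the $\theta$-dynamics on $E$.
\end{remark}

Section 3 explains the method. Section 4 treats the linearized dynamics and Section 5 the nonlinear one. The results above are proved in Section 6, except for the optimality of $\gamma$, which is in the Appendix.

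\section{Tagged Particles for Random Coupled Maps}

\subsection{Ellipticity}
By (i), (ii) and (iv), $p_t$ is a stochastic matrix with exponentially decaying rows. Matrices act on measures from the right and on functions from the left. We put $P_{s,t}=p_s\cdots p_{t-1}$.

The walk with steps uniform on $U$ is centered and strongly aperiodic. By the local limit theorem it can reach $0$ and all its neighbours in exactly $k$ steps, for every large $k$. Concatenating such paths, we find $b_0>0$ and $k_0\ge1/b_0$ such that
\begin{equation}\label{cone}
E_{t+k}(y)\ge\kappa^kE_t(x),\quad P_{t,t+k}(x,y)\ge\kappa^k\qquad\text{if }k\ge k_0,\ |y-x|\le b_0k.
\end{equation}

\subsection{The nonlinear dynamics as a random walk}
The derivative of $f_t$ at $E\ne0$ may have negative entries. Nevertheless, the energy is always carried by a Markov chain. Write $\bar E(x)=\sum_ze^{-c_0|x-z|/2}E(z)$.

\begin{lemma}\label{flow}
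For every solution of \eqref{dyn} there are stochastic matrices $\pi_t$ with
\[
E_{t+1}=E_t\pi_t,\qquad \pi_t(x,y)\le Ce^{-c|x-y|},\qquad\|\pi_t(x,\cdot)-p_t(x,\cdot)\|_1\le C\bar E_t(x).
\]
\end{lemma}

\begin{proof}
Drop the index $t$. For $0\le E'\le E$, (iv) gives
\[
\partial_{E(x)}f(y,E')\le p^+(x,y):=p(x,y)+Ce^{-c_0|x-y|/2}\bar E(x).
\]
Let $A,B\subset\Z^d$. Integrate from $E\one_A$ to $E$, and apply (i) and (ii) to $E\one_A$:
\[
\sum_{y\in B}f(y,E)\le\sum_{x\in A}E(x)+\sum_{x\notin A,\,y\in B}E(x)p^+(x,y).
\]
So every cut has capacity at least $\|E\|_1$ in the bipartite network with supplies $E(x)$, demands $f(y,E)$ and edge capacities $E(x)p^+(x,y)$. Apply the max-flow min-cut theorem in growing boxes, and take a subsequential limit. As the capacities are summable, we get a flow which uses all the supplies and meets all the demands. Write it as $E(x)\pi(x,y)$, with $\pi(x,\cdot)=p(x,\cdot)$ if $E(x)=0$. Then $\pi$ is stochastic and $\pi\le p^+$, which gives both bounds.
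\end{proof}

We use $\pi$ only at fixed $\omega$, so its measurability plays no role. For any evolution $w_{q+1}=w_q\pi_q$ we have Duhamel's formula
\begin{equation}\label{duh}
w_t(y)=w_sP_{s,t}(y)+\sum_{s\le q<t}S_q,\qquad S_q=\big(w_q(\pi_q-p_q)P_{q+1,t}\big)(y).
\end{equation}

\subsection{Strong disorder}
There is no small parameter with which to start the renormalization of \cite{BK}. We start instead from an entropy bound, in the spirit of \cite{BDKY}, which shows that the walk forgets its starting point. To decouple the walk from the environment ahead of it we force it to pause, a device related to that of \cite{CZ}. Self-averaging then comes from the separation of two walks in the same environment, as in \cite{BS}. Regularity is deduced from homogenization, following the principle of \cite{AL}.

\subsection{Large energy}
Formula \eqref{duh} is useful only when the density is small. The main task is therefore to show that lumps of energy evaporate.

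We switch off the nonlinearity on a set $\Gamma$ of points near which the density exceeds a level $\eta$. The modified walk satisfies heat kernel bounds. The key fact is that from any point of $\Gamma$ it very soon reaches the set $\Sigma=\{E\ge\lambda\}$, where $\lambda$ is only slightly smaller than $\eta$.

Suppose a lump persists, and let it emit modified walkers at such a rate that their density stays below $\lambda$. On $\Sigma$ they are dominated by the true energy, and outside $\Gamma$ they move as the true energy does. So their total mass cannot much exceed $M$, which bounds the lifetime of the lump. For $d=1$ the quadratic term is marginal, and we also need a cancellation due to the reflection symmetry.

\section{Random Walk in a Random Environment}

\subsection{Conventions and localization}\label{conv}
Let $n$ be a large parameter. A quantity is \emph{negligible} if it is $O(n^{-K})$ for every $K$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if for each $\ep>0$ we have $|X|\le n^\ep Y$ w.o.p., uniformly in the other parameters. Polynomially many such bounds hold simultaneously. We omit negligible errors and the rounding of powers of $n$ to integers.

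Put $r=(\log n)^{9/8}$ and $R=4r$. To \emph{truncate} $p$, replace each row $p_t(x,\cdot)$ by its conditional expectation given the spins within distance $r$ of $(t,x)$, and replace jumps longer than $r$ by staying put. This preserves ellipticity and changes the row by $O(e^{-cr})$ in $\ell^1$. Over polynomial times the effect is negligible, and we use the truncated kernel whenever we appeal to mixing.

Let $\CF_t$ be generated by the truncated rows before time $t$ in a box of polynomial size, and by the walks up to time $t$. Let $Z$ be a polynomially bounded function of polynomially many rows at times $\ge t+R$. Applying \eqref{mix} to $\|Z\|_\infty\pm Z$ shows that
\begin{equation}\label{dec}
\|\EE(Z\mid\CF_t)-\EE Z\|_\infty\ \text{ is negligible}.
\end{equation}
Rows separated by $R$ in space decouple in the same way. When walks are present, $\PP$ and $\EE$ include the average over them.

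We use Azuma's inequality and Freedman's inequality \cite{Fr}. The latter says that a martingale $S$ started at $0$, with increments bounded by $b$ and sum of conditional variances $V$, satisfies $\PP(|S|\ge x,V\le v)\le2e^{-x^2/2(v+bx)}$.

\subsection{The linear estimates}
Let $X$ be the walk from $(0,0)$, and put $\mu_n=P_{0,n}(0,\cdot)$, $\nu_n=\EE\mu_n$ and $\beta=\frac12-\gamma$. By (iii), $\nu_n$ is centered and has scalar covariance. The symbol $\nabla$ denotes a forward difference, in the first variable for a kernel. We also write $G_n$ for the kernel $G_n(y-x)$ on $\Z^d$. By Poisson summation, these kernels form a stochastic semigroup up to errors exponentially small in the shortest time involved. Finally,
\[
\Delta_{s,t}(x)=\max_{|e|=1}\|P_{s,t}(x+e,\cdot)-P_{s,t}(x,\cdot)\|_1 .
\]

\begin{proposition}\label{heat}
{\rm(a)} For all $\ep,K>0$, w.o.p.\ $\mu_n(|y|>n^{1/2+\ep})\le n^{-K}$.

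{\rm(b)} $\Delta_{0,n}(x)\prec n^{-1/2}$, $\ P_{0,n}(x,y)\prec n^{-d/2}$ and $\nabla P_{0,n}(x,y)\prec n^{-(d+1)/2}$.

{\rm(c)} There is $D>0$ such that $(P_{0,n}-G_n)\varphi(0)\prec n^\beta$ for each deterministic $1$-Lipschitz $\varphi$ with $\varphi(0)=0$.
\end{proposition}

Define $\rho^n_t(y)=\sum_xP_{t-n,t}(x,y)$ and, for $d=1$, $\sigma^n_t(x)=\sum_yy\,\nabla P_{t,t+n}(x,y)$.

\begin{proposition}\label{llt}
The limit $\rho=\lim\rho^n$ exists and is positive, with mean one and all moments finite. Moreover $\rho-\rho^n\prec n^{-\gamma}$, and
\begin{gather}
P_{0,n}(x,y)=G_n(y-x)\rho_n(y)+O_\prec(n^{-d/2-\gamma}),\label{llt1}\\
|Q|^{-1}\textstyle\sum_{y\in Q}\rho_t(y)=1+O_\prec(n^{-\gamma})\quad\text{for a cube $Q$ of side $n$}.\label{avg}
\end{gather}
For $d=1$ the limit $\sigma=\lim\sigma^n$ exists and has all moments finite. Moreover $\sigma-\sigma^n\prec n^{-1/4}$, and
\begin{equation}\label{llt2}
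\nabla P_{0,n}(x,y)=\sigma_0(x)\,\nabla G_n(x,y)\,\rho_n(y)+O_\prec(n^{-5/4}).
\end{equation}
\end{proposition}

\begin{proposition}\label{ld}
For every $b>0$ there are $C,c>0$ such that $\nu_k(|y|>bk)\le Ce^{-ck}$ for all $k$.
\end{proposition}

The bounds of the first two propositions hold for all durations $m\le n$, with $\prec$ referring to $n$. Indeed, for $m\le n^\ep$ they are trivial up to a factor $n^{C\ep}$.

\subsection{Loss of memory}

\begin{lemma}\label{return}
W.o.p.\ $P_{0,n}(0,0)\ge\exp(-n^{5/6})$.
\end{lemma}

\begin{proof}
Consider a walk which alternately stands still for $R$ steps and follows $p$ for $\sqrt n$ steps. Stop it after a whole number of rounds, at a time in $[n-2n^{4/5},n-n^{4/5}]$. By \eqref{dec} and symmetry, the increment in each round has negligible conditional mean. By Azuma's inequality the endpoint is $O_\prec(n^{3/4})$. So w.o.p.\ it lies within $b_0n^{4/5}$ of $0$ with quenched probability at least $1/2$. By \eqref{cone}, the true walk imitates the pauses and then returns to $0$ at a cost $\kappa^{R\sqrt n+2n^{4/5}}$.
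\end{proof}

\begin{lemma}\label{memory}
We have $\EE\Delta_{0,n}(0)\prec n^{-1/2}$. If $X,X'$ are independent walks from $(0,0)$ in the same environment, then $\EE|X_n-X_n'|^2\ge n^{1-o(1)}$.
\end{lemma}

\begin{proof}
Let $\Phi(x)$ be either $\delta_x\in\ell^1(\Z^d)$ or $x\in\R^d$. Put
\[
g_t=P_{t,n}\Phi,\qquad\delta_t(x)=\max_{|e|=1}\|g_t(x+e)-g_t(x)\|,\qquad a_t=\EE\delta_t(0)^2.
\]
By \eqref{cone} and the triangle inequality,
\[
\CD:=\sum_{t=0}^{n-k_0}\EE\|g_{t+k_0}(X_{t+k_0})-g_t(X_t)\|^2\ge c\sum_{t=0}^{n-k_0}\EE\sum_x\mu_t(x)\delta_{t+k_0}(x)^2 .
\]
We have to decouple the two factors on the right. Let $2R\le t\le n-R$, put $\chi=\frac12\exp(-R^{5/6})=n^{-o(1)}$, and let $B_x$ be the event $P_{t-R,t}(x,x)<\chi$. The truncation error is much smaller than $\chi$. So by Lemma \ref{return}, $\PP(B_x)$ is smaller than any power of $1/r$. We have
\[
\mu_t(x)\ge\chi\,\mu_{t-R}(x)(1-\one_{B_x}),
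\]
and by \eqref{dec}, $\EE\sum_x\mu_{t-R}(x)\delta_{t+k_0}(x)^2=a_{t+k_0}$. In the term with $\one_{B_x}$ we use the finite range:
\[
\mu_{t-R}(x)\le\sum_{|z-x|\le rR}\mu_{t-2R}(z),\qquad\delta_{t+k_0}(x)\le2\sum_{|z-x|\le rR}\delta_{t+R}(z).
\]
The three factors are now separated by time gaps $R$. So this term is at most $r^C\max_x\PP(B_x)\,a_{t+R}\le\frac12a_{t+R}$. Sum over $t$. Since $a_t\le r^C$ for $t\ge n-R$, we obtain
\begin{equation}\label{transfer}
\sum_{t=3R}^{n-R}a_t\prec1+\CD.
\end{equation}

At fixed $\omega$, $g_t(X_t)$ is a martingale. For $\Phi(x)=\delta_x$, Pinsker's inequality bounds the $t$-th term of $\CD$ by twice the mean decrease of the entropy of $g_t(X_t)$ over $k_0$ steps. The entropy of $\mu_n$ is $O(\log n)$, so $\CD\le C\log n$. By stationarity and the $\ell^1$ contraction, $a_t$ is nondecreasing in $t$. Hence $a_0\prec1/n$.

For $\Phi(x)=x$ we have $a_t\ge1$, because $\EE(g_t(e)-g_t(0))=e$. Orthogonality of martingale increments gives $\CD\le k_0\EE|X_n-X'_n|^2$. Now apply \eqref{transfer}.
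\end{proof}

The finite range also gives
\begin{equation}\label{gap}
\|P_{t,t+m}(x,\cdot)-P_{t+R,t+m}(x,\cdot)\|_1\le\sum_{|z-x|\le rR}\Delta_{t+R,t+m}(z).
\end{equation}
Let $m\le n$ be at least a fixed positive power of $n$. By \eqref{dec} and Lemma \ref{memory}, the right side has conditional mean $O_\prec(m^{-1/2})$ given $\CF_t$. Therefore, uniformly in the conditioning,
\begin{align}
\|\mathrm{Law}(X_{t+m}-X_t\mid\CF_t)-\nu_m\|_1&\prec m^{-1/2},\label{fresh}\\
\EE\big(\|P_{t,t+m}(x,\cdot)-P_{t,t+m}(x',\cdot)\|_1\mid\CF_t\big)&\prec|x-x'|\,m^{-1/2}.\label{merge}
\end{align}

\subsection{The averaged walk}

\begin{lemma}\label{annealed}
We have $|X_n|\prec\sqrt n$. There is $D>0$ such that $\|\nu_n-G_n\|_1\prec n^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose $|X_n|\prec n^\alpha$, which is true for $\alpha=1$. Cut $[0,n]$ into blocks of length $m\asymp\sqrt n$, and discard the increments longer than $m^{\alpha+\ep}$. By \eqref{fresh} and symmetry, each increment has conditional mean $O_\prec(m^{\alpha+\ep-1/2})$. Azuma's inequality gives $|X_n|\prec m^{\alpha+1/2}\asymp n^{\alpha/2+1/4}$. Iteration proves the first claim.

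For $n'\le n$ let $\zeta=\nu_{n+n'}-\nu_{n'}*\nu_n$. By \eqref{fresh} and the first claim,
\begin{equation}\label{zeta}
\sum_x|x|^j|\zeta(x)|\prec n^{(j-1)/2},\qquad j\le3.
\end{equation}
So $V_n=\EE|X_n|^2$ satisfies $V_{n+n'}-V_n-V_{n'}\prec\sqrt n$. A sequence which is additive up to an error $O((n+n')^\theta)$, with $\theta<1$, has a limit $D=\lim V_n/n$ \cite{dBE}. Repeated doubling gives $V_n=Dn+O_\prec(\sqrt n)$. By Lemma \ref{memory}, $\|\nu_n-\nu_n(\cdot-e)\|_1\prec n^{-1/2}$. This forces $V_n\ge n^{1-o(1)}$, so $D>0$.

Let $\omega_n=\sup_\xi|\xi|^{-3}|\hat\nu_n(\xi)-e^{-V_n|\xi|^2/2d}|$, which is finite by Taylor's formula. By \eqref{zeta}, both $\hat\zeta(\xi)$ and $e^{-V_{n+n'}|\xi|^2/2d}-e^{-(V_n+V_{n'})|\xi|^2/2d}$ equal
\[
-(V_{n+n'}-V_n-V_{n'})|\xi|^2/2d+O_\prec(n|\xi|^3).
\]
Hence $\omega_{n+n'}\le\omega_n+\omega_{n'}+O_\prec(n)$, and repeated halving gives $\omega_n\prec n$. Thus
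\begin{equation}\label{four}
\hat\nu_n(\xi)-e^{-Dn|\xi|^2/2d}\prec n|\xi|^3+\sqrt n|\xi|^2.
\end{equation}

Finally cut $[0,n]$ into $n^\ep$ blocks of nearly equal length $m$, and let $\nu'$ be the convolution of the corresponding $\nu_m$. By \eqref{fresh}, $\|\nu_n-\nu'\|_1\le n^{-1/2+C\ep}$. The bound on translates gives $|\hat\nu_m(\xi)|\prec m^{-1/2}/|\xi|$ on $[-\pi,\pi]^d$. So $\hat\nu'$ is negligible for $|\xi|\ge n^{-1/2+\ep}$. For smaller $\xi$ apply \eqref{four} to each factor. Fourier inversion gives $\|\nu'-G_n\|_\infty\le n^{-(d+1)/2+C\ep}$, and both functions have negligible mass outside $|x|\le n^{1/2+C\ep}$.
\end{proof}

\subsection{Self-averaging}
Let $0<\alpha\le\frac12$, $K=n^{\alpha/2}$ and $h=\lfloor n/K\rfloor$. Put
\[
\Pi_j=\mu_{jh}\otimes\mu_{jh}\big(|x-x'|\le\sqrt h\big).
\]
Cover $\Z^d$ by cubes and use the Schwarz inequality. This shows that multiplying or dividing the radius $\sqrt h$ by $s\ge1$ changes $\Pi_j$ by a factor at most $Cs^d$.

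\begin{lemma}\label{two}
$\sum_{j<K}\Pi_j\prec\sqrt K$.
\end{lemma}

\begin{proof}
Let $Y_j=X_{jh}-X'_{jh}$. Let $\xi_j$ be the difference of the next $h$-step increments of the two walks, each replaced by $0$ if it is longer than $h^{1/2+\ep}$. W.o.p.\ $Y_{j+1}=Y_j+\xi_j$. By \eqref{fresh}, $\EE(\xi_j|\CF_{jh})\prec h^\ep$.

Let $I_j$ be the indicator of $|Y_j|\le h^{1/2-3\ep}$. Suppose $I_j=1$. By \eqref{gap} and \eqref{merge}, the conditional law of the two endpoints is within $O_\prec(h^{-3\ep})$ of the averaged law of two walks started at one point. So Lemma \ref{memory} gives $\EE(|\xi_j|^2|\CF_{jh})\ge h^{1-\ep}$.

The function $\phi(y)=(h+|y|^2)^{1/2}$ is $1$-Lipschitz, and its Hessian is at least $h/\phi^3$. Hence
\[
\EE\big(\phi(Y_j+\xi_j)-\phi(Y_j)\mid\CF_{jh}\big)\ge ch^{1/2-4\ep}I_j-h^{2\ep}.
\]
Since $\phi(Y_K)\prec\sqrt{Kh}$ and $K\le h$, Azuma's inequality gives $\sum_jI_j\prec h^{C\ep}\sqrt K$. Take the expectation over the walks at fixed $\omega$.
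\end{proof}

Let $\CH(\alpha)$ be the statement that $\mu_n(\varphi)-\nu_n(\varphi)\prec n^\alpha$ for each deterministic $1$-Lipschitz $\varphi$. Lemma \ref{annealed} gives $\CH(\frac12)$.

\begin{lemma}\label{step}
If $\CH(\alpha)$ holds and $\sum_{j<K}\Pi_j\prec K^{2b}$ with $b\ge0$, then $\CH(\alpha-\frac\alpha2(\alpha-b))$ holds.
\end{lemma}

\begin{proof}
The functions $\varphi_j(x)=\sum_y\nu_h^{*(K-j)}(y)\varphi(x+y)$ are $1$-Lipschitz, and
\[
\mu_{Kh}(\varphi)-\varphi_0(0)=\sum_{j<K}\mu_{jh}(\zeta_j),\qquad\zeta_j=P_{jh,(j+1)h}\varphi_{j+1}-\varphi_j\prec h^\alpha.
\]
Define $\zeta_j'(x)$ as follows. Take the quenched mean of $\varphi_{j+1}(X_{(j+1)h})-\varphi_{j+1}(x)$ for the walk started at $(jh+R,x)$, keeping only the paths which stay within $h^{1/2+\ep}$ of $x$. Subtract its expectation, and cut off the result at $\pm h^{\alpha+\ep}$. W.o.p.\ the restriction on paths has negligible effect and the cutoff is inactive.

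By \eqref{dec} and decoupling in space, $\mu_{jh}(\zeta'_j)$ has negligible conditional mean given $\CF_{jh}$, and conditional variance at most $h^{2\alpha+C\ep}\Pi_j$. Freedman's inequality gives $\sum_j\mu_{jh}(\zeta_j')\prec h^{\alpha+C\ep}K^b$.

By \eqref{gap}, $|\zeta_j(x)-\zeta'_j(x)|$ is w.o.p.\ at most
\[
C\min\Big\{h^{\alpha+\ep},\ h^{2\ep}+h^{1/2+\ep}\sum_{|z-x|\le rR}\Delta_{jh+R,(j+1)h}(z)\Big\}.
\]
This has conditional mean $O_\prec(h^{2\ep})$. By Freedman's inequality again, these differences contribute $O_\prec(h^{C\ep}(K+h^\alpha))$. As $K\le h^\alpha$, we get $\mu_{Kh}(\varphi)-\varphi_0(0)\prec h^\alpha K^b$. The last $n-Kh<K$ steps add $O(K)$. Taking expectations, we may replace $\varphi_0(0)$ by $\nu_n(\varphi)$.
\end{proof}

The two lemmas give $\CH(7/16)$. Let $\delta=1/(16(d+2))$, and apply $\CH(7/16)$ to each member of a Lipschitz partition of unity of mesh $n^{1/2-\delta}$. Only $O_\prec(n^{d\delta})$ members matter. Every $1$-Lipschitz function vanishing at $0$ is, in the relevant region, within $Cn^{1/2-\delta}$ of a combination of them with coefficients $O_\prec(\sqrt n)$. So the Wasserstein distance satisfies
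\begin{equation}\label{wass}
W_1(\mu_n,\nu_n)\prec n^{1/2-\delta}+n^{(d+1)\delta+7/16}=2n^{1/2-\delta}.
\end{equation}

\subsection{Proof of Proposition \ref{heat}}
Part (a) follows from Lemma \ref{annealed} and Markov's inequality. For (b), put $a=\delta/8$. We first show that
\begin{equation}\label{doeblin}
\|P_{0,n}(x,\cdot)-P_{0,n}(x',\cdot)\|_1\prec n^{-a}\qquad\text{if }|x-x'|\le n^{1/2-a}.
\end{equation}
Fix an integer $J$, and couple two walks in $J$ rounds of two phases each. Once they have met, they move together. The coupling in each phase depends only on the rows of that phase.

The first phase lasts $n/2J$ steps, and maximizes the probability of ending within distance $n^{1/2-4a}$. Suppose it starts at distance at most $n^{1/2-a}$. By \eqref{wass} and Lemma \ref{memory}, its quenched probability of failure is $O_\prec(n^{-a})$, simultaneously for all starting points.

The second phase lasts $n^{1-3a}$ steps and is a maximal coupling. After a successful first phase, it fails with averaged conditional probability at most $n^{-a}$, by \eqref{merge}. Even then, by (a), it leaves the walks within distance $n^{1/2-a}$.

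So the averaged probability of $J$ rounds with a successful first phase and a failed second phase is at most $n^{-Ja}$. The quenched probability of this event exceeds $1/n$ with probability at most $n^{1-Ja}$. As $J$ is arbitrary, \eqref{doeblin} follows.

Let $m=n^{1-2a-\ep}$. The measure $P_{0,m}(e,\cdot)-P_{0,m}(0,\cdot)$ has zero total mass. By (a), it is negligible outside a set of diameter $n^{1/2-a}$. So \eqref{doeblin} gives $\Delta_{0,n}(0)\prec n^{-a}\Delta_{0,m}(0)$. An exponent $\alpha$ in $\Delta_{0,n}\prec n^{-\alpha}$ thus improves to $\alpha(1-2a)+a$. Starting from $0$, the iterates tend to $1/2$.

Next let $m=n^{1-\delta/(d+1)}$. By \eqref{wass} and Lemma \ref{annealed}, $\mu_{n-m}$ gives a ball of radius $\sqrt m$ a mass
\[
O_\prec\big((m/n)^{d/2}+n^{1/2-\delta}m^{-1/2}\big)=O_\prec\big((m/n)^{d/2}\big).
\]
By (a), a bound $P_{0,m}\prec m^{-\alpha}$ therefore implies $P_{0,n}\prec(m/n)^{d/2}m^{-\alpha}$. The iterated exponents tend to $d/2$. The third bound in (b) follows from the first two by splitting $[0,n]$ in half.

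Now $\Pi_j\prec(1+j)^{-d/2}$, so Lemma \ref{step} applies with $b=\beta$. Iteration gives $\CH(\alpha)$ for all $\alpha>\beta$. With Lemma \ref{annealed} this proves (c).\qed

\subsection{Proof of Proposition \ref{llt}}
Write $\CR_{s,t}=P_{s,t}-G_{t-s}$. The function $P_{t,t+m}(\cdot,y)$ is within $O_\prec(m^{-(d+1)/2})$ of $P_{t+R,t+m}(\cdot,y)$. The latter is decoupled from $\CR_{s,t}$ and has Lipschitz constant $O_\prec(m^{-(d+1)/2})$. So Proposition \ref{heat}(c) gives
\begin{equation}\label{RP}
\CR_{s,t}P_{t,t+m}(x,y)\prec m^{-d/2-\gamma}\qquad\text{if }t-s\asymp m,
\end{equation}
and only $|x-y|\prec\sqrt m$ matters. Summing over $x$, we get $\rho^{n'}-\rho^n\prec n^{-\gamma}$ for $2n\le n'\le4n$. Since $\rho^n\le Cn^d$ and $\EE\rho^n=1$, the sequence converges almost surely and in every $L^q$, at the stated rate, to a limit of mean one.

By Proposition \ref{heat}(a), $\sum_{y\in Q}\rho_t^n(y)=|Q|+O_\prec(n^{d-1/2})$, which gives \eqref{avg}. By \eqref{cone}, $\rho_t(y)\ge\kappa^k\rho_{t-k}(x)$ for $|x-y|\le b_0k$. With \eqref{avg} and $k\to\infty$ this shows that $\rho>0$.

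Take $n=m_0>m_1>\dots>m_J\asymp n^\ep$ with $m_{i+1}=\lceil m_i/2\rceil$, and let $G_0$ be the identity. Then
\[
P_{-n,0}=G_{n-m_J}P_{-m_J,0}+\sum_{i<J}G_{n-m_i}\CR_{-m_i,-m_{i+1}}P_{-m_{i+1},0}.
\]
In the $(x,y)$ entry of each term, replace $G_{n-m_i}(x,z)$ by $G_n(x,y)$. The resulting terms add up to $G_n(x,y)\rho^n_0(y)$, as one sees by summing the identity over $x$. For $i=0$, both the old and the new term are $O_\prec(n^{-d/2-\gamma})$ by \eqref{RP}. For $0<i<J$ the error is $O_\prec(n^{-(d+1)/2}m_i^{1/2-\gamma})$. In the first term it is $O_\prec(n^{-(d+1)/2+\ep})$. This proves \eqref{llt1}.

Let $d=1$ and $\iota(x)=x$. For $2n\le n'\le4n$,
\[
\sigma_0^{n'}-\sigma_0^n=\nabla P_{0,n}\CR_{n,n'}\iota\prec n^{-1/2}n^{1/4},
\]
so $\sigma^n$ converges in the same way. Given a $1$-Lipschitz $\varphi$, put $\theta=\nabla G_n\varphi(0)$. Apply
\[
\nabla P_{0,n}=\nabla P_{0,m_J}G_{n-m_J}+\sum_{i<J}\nabla P_{0,m_{i+1}}\CR_{m_{i+1},m_i}G_{n-m_i}
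\]
to $\varphi-\theta\iota$ at the origin. On the region $|x|\prec\sqrt{m_i}$, the function $G_{n-m_i}(\varphi-\theta\iota)$ has Lipschitz constant $O_\prec(\sqrt{m_i/n})$. So the $i$-th term is $O_\prec(m_i^{1/4}n^{-1/2})$, and the first term is $O_\prec(n^{-1/2+\ep})$. Hence
\[
\nabla P_{0,n}\varphi(0)=\sigma_0(0)\nabla G_n\varphi(0)+O_\prec(n^{-1/4}).
\]
As for \eqref{RP}, we may use this with $\varphi=nP_{n,n'}(\cdot,y)$, where $n'\in\{2n,2n+1\}$. Evaluating $\nabla G_n\varphi(0)$ by \eqref{llt1} gives \eqref{llt2}.\qed

\subsection{Proof of Proposition \ref{ld}}
Fix $\theta$, and then a large $n$. Tile $\Z^d$ by cubes of side $n^{2/3}$, and write $|Q-Q'|$ for the distance between centers. We choose a bound $Z_j(Q,Q')$ on $\max_{x\in Q}P_{jn,(j+1)n}(x,Q')$. For $|Q-Q'|\ge C_1n$, the exponential tails allow the constant $e^{-c|Q-Q'|}$. Otherwise we take the same maximum for the truncated kernel, plus the negligible truncation error. By Lemma \ref{annealed}, $\|Z_j(Q,Q')\|_{L^2}$ is negligible unless $Q'$ equals or touches $Q$. So for $n$ large,
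\[
\sum_{Q'}e^{\theta|Q-Q'|/n}\|Z_j(Q,Q')\|_{L^2}\le3^d+1.
\]
Separate even and odd $j$ by the Schwarz inequality, and apply \eqref{mix}. For any sequence of cubes,
\[
\EE\prod_jZ_j(Q_j,Q_{j+1})\le\prod_j2\|Z_j(Q_j,Q_{j+1})\|_{L^2}.
\]
Summing over the sequences gives $\EE e^{\theta|X_{Jn}|/n}\le C(2\cdot3^d+2)^J$. Choose $\theta$ with $e^{\theta b}>2\cdot3^d+2$. Fewer than $n$ further steps only change the constant $C$.\qed

\section{The Nonlinear Analysis}

From now on the large parameter is $T$. Fix $A\ge2$, and let $E_0\in B_M$ be supported in $|x|\le T^A$. All our walks have exponential tails. So up to time $3T$, the measures below have negligible mass outside the box $|x|\le2T^A$. We use the estimates of Section 4 at all points of a slightly larger box. Every assertion of this section holds w.o.p.\ \emph{simultaneously for all such $E_0$}, because the exceptional events do not involve the solution. Our aim is the following bound.

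\begin{proposition}\label{decay}
$\|E_T\|_\infty\prec T^{-d/2}$.
\end{proposition}

\subsection{The modified walk}
Set
\[
a=\frac1{2000},\qquad L=T^{1/80},\qquad\ell=T^\ep,\qquad
\eta=\begin{cases}T^{-1/2+a},&d=1,\\T^{-3/4},&d\ge2,\end{cases}
\]
with $\ep$ sufficiently small. Exponents $C$ in $\ell^C$ do not depend on $\ep$. Tile $\Z^d$ by cubes $Q$ of side $L$, and let $3Q$ be the concentric cube of side $3L$. Let $\Gamma$ be the set of $(t,x)$ such that
\begin{equation}\label{Gamma}
\sum_{|y-x|\le\ell}E_t(y)\ge\eta\qquad\text{and}\qquad\max_{3Q}E_t\ge\ell\eta,\quad\text{where }Q\ni x.
\end{equation}
The second condition matters only for $d=1$. Define $\tilde\pi_t(x,\cdot)$ to be $p_t(x,\cdot)$ on $\Gamma$ and $\pi_t(x,\cdot)$ elsewhere. By Lemma \ref{flow},
\begin{equation}\label{small}
\|\tilde\pi_t(x,\cdot)-p_t(x,\cdot)\|_1\le C\min\{\ell\eta,\bar E_t(x)\}.
\end{equation}

\begin{proposition}\label{kernel}
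Let $w_{t+1}=w_t\tilde\pi_t$ for $s\le t<T$, with $w\ge0$, $\|w_s\|_1\le M$ and $\|w_s\|_\infty\le Mb^{-d/2}$, where $1\le b\le T$. Then $\|w_t\|_\infty\le\ell^C(b+t-s)^{-d/2}$.
\end{proposition}

\begin{proposition}\label{hit}
Let $C_0$ be a sufficiently large constant, and put
\[
\lambda=\eta\ell^{-C_0},\qquad\Sigma=\{(t,x):E_t(x)\ge\lambda\}.
\]
The $\tilde\pi$-walk from any $(s,x)\in\Gamma$ with $s\le T$ visits $\Sigma$ during $(s,s+\ell^9]$ with probability at least $1-T^{-2}$.
\end{proposition}

\subsection{Proof of Proposition \ref{decay}}
Suppose that for each $s<T/4$ there is a point $(s,x_s)\in\Sigma$. Release at each of these points a particle of mass $m_0$ which moves by $\tilde\pi$. By Proposition \ref{kernel} with $b=1$, the expected mass at any site, at any time up to $T$, is at most
\[
m_0\ell^C\sum_{j\le T}(1+j)^{-d/2}\le m_0\ell^{C'}T^{2\beta}.
\]
Choose $m_0$ so that the right side equals $\lambda$.

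Call a particle \emph{real} at time $t$ if it was outside $\Gamma$ at all times in $[\tau,t)$, where $\tau\le t$ is the time of its last visit to $\Sigma$. Let $w_t$ be the expected mass distribution of the real particles. We claim that $w_t\le E_t$. On $\Sigma$ this holds because $w_t\le\lambda$. Outside $\Sigma$, a real particle was real one step earlier and has just moved by $\pi$. So there, by induction,
\[
w_t\le w_{t-1}\pi_{t-1}\le E_{t-1}\pi_{t-1}=E_t.
\]

By Proposition \ref{hit}, with probability at least $1-1/T$, every visit of a given particle to $\Gamma$ is followed within $\ell^9$ steps by a visit to $\Sigma$. Such a particle is real at some time in $[T/2,T/2+\ell^9]$. Summing $\|w_t\|_1\le M$ over these times gives $m_0T/8\le(\ell^9+1)M$. This means $\eta\le\ell^CT^{2\beta-1}$. For small $\ep$ this is false, since $2\beta-1$ is $-1/2$ for $d=1$ and $-1$ for $d\ge2$.

Hence $\|E_s\|_\infty<\lambda$ for some $s<T/4$. Now let $w$ be the $\tilde\pi$-evolution of $E_s$. Proposition \ref{kernel} with $b=(M/\lambda)^{2/d}$ gives $\|w_t\|_\infty\le\ell^C\lambda<(3\ell)^{-d}\eta$, if $C_0$ is large. As long as $w_t=E_t$, the set $\Gamma$ thus has no point at time $t$, and so $w_{t+1}=E_{t+1}$. Therefore $E_T=w_T\le\ell^CT^{-d/2}$, and $\ep$ is arbitrarily small.\qed

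\subsection{Proof of Proposition \ref{hit}}
We first prove a weaker statement for the linear walk.

\begin{lemma}\label{harnack}
There is a constant $A_0$ with the following property. Fix $\theta\in(0,1)$ and let $h=T^\theta$. For all $s\le T$ and all $y$ in the box, the $p$-walk from $(s,y)$ visits
\[
\Sigma'=\big\{(t,z):E_t(z)\ge h^{-A_0}\min(1,E_s(y))\big\}
\]
during $[s+h,s+2h]$ with probability at least $1-h^{-1/3}$.
\end{lemma}

\begin{proof}
Let $k=C_1\log h$ with $C_1$ large. If $\bar E_t(x)>h^{-2}$, some site within $b_0k/2$ of $x$ has energy at least $h^{-3}$. So by \eqref{cone}, for a constant $A_1$,
\begin{equation}\label{refill}
\bar E_t(x)>h^{-2},\quad|z-x|\le b_0k/2\quad\Longrightarrow\quad E_{t+k}(z)\ge h^{-A_1}.
\end{equation}

Call $t\in[s,s+2h]$ \emph{bad} if $P_{t,t+k}(x,\{|z-x|>b_0k/2\})>h^{-2}$ for some $x$ with $|x-y|\le h^2$. This implies the same event for the truncated kernel with half the threshold. By Proposition \ref{ld}, that event has probability at most $h^{-2}$ if $C_1$ is large. By \eqref{mix}, for fixed $J$, the probability of finding $J$ bad times at mutual distance at least $k+R$ is $O(h^{-J})$. So the number of bad times is $O_\prec(1)$. We can therefore choose $t_1\in[s+h,s+2h-k]$ with no bad time in $[t_1-h^{9/10},t_1+k]$.

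Define a process $Y$ from $(s,y)$ as follows. Suppose it is at $(t,x)$ with no excursion in progress. If $t$ is not bad, $|x-y|\le h^2$ and $\bar E_t(x)>h^{-2}$, it makes an \emph{excursion} of $k$ steps of the $p$-walk. Otherwise it makes one step of $\pi$. An excursion \emph{succeeds} if it ends within $b_0k/2$ of its start. All excursions succeed with probability $1-O(1/h)$.

Let $w_t(z)$ be the probability that $Y_t=z$, that no excursion is in progress, and that all earlier ones succeeded. Put $\lambda_0=h^{-A_1}\min(1,E_s(y))$. Then $\lambda_0w_t\le E_t$. At the endpoint of a successful excursion this follows from \eqref{refill}. At any other point with $t>s$ we have $w_t\le w_{t-1}\pi_{t-1}$, and it follows by induction.

Take $A_0=A_1+2d+2$. Then $w_t\le h^{-2d-2}$ outside $\Sigma'$, and only $O(h^{2d})$ sites matter. At some time in $[t_1,t_1+k]$ no excursion is in progress. Hence $Y$ avoids $\Sigma'$ throughout this interval with probability $O(1/h)$.

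It remains to compare $Y$ with the $p$-walk. Let $g_t(x)$ be the probability that the $p$-walk from $(t,x)$ avoids $\Sigma'$ throughout $[t_1,t_1+k]$. Replace the steps of $Y$ by $p$-steps one at a time, starting from the last. At a time which is not bad, the conditional law of the step is within $Ch^{-2}$ of $p_t$. These times change the avoidance probability by $O(1/h)$ in total. At a bad time $t<t_1$, $g_{t+1}$ has Lipschitz constant $O_\prec(h^{-9/20})$ by Proposition \ref{heat}(b). So the bad times contribute $O_\prec(h^{-9/20})$.
\end{proof}

Now let $(s,x)\in\Gamma$. There is $y$ with $|y-x|\le\ell$ and $E_s(y)\ge(3\ell)^{-d}\eta$. Put $J=\lceil6/\ep\rceil$ and $h_i=\ell^{4+4i/J}$ for $0\le i\le J$. If $C_0>8A_0+d$, then $\Sigma'\subset\Sigma$ at each scale $h_i$. Put $s_i=s+2h_{i-1}$, and call $x'$ \emph{central} at stage $i$ if $|x'-y|\le(h_{i-1}h_i)^{1/4}$.

The ratio $h_i/h_{i-1}$ is a fixed positive power of $T$. So for central $x'$, formula \eqref{llt1} and Proposition \ref{heat}(a) give
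\[
P_{s_i,s+h_i}(x',\cdot)\le2P_{s,s+h_i}(y,\cdot)+\big(\text{a measure of mass }O_\prec(h_i^{-1/4})\big).
\]
By Lemma \ref{harnack}, the $p$-walk from $(s_i,x')$ avoids $\Sigma$ up to time $s+2h_i$ with probability at most $h_i^{-1/5}$. By \eqref{small}, the $\tilde\pi$-walk does so with probability at most $h_i^{-1/5}+C\ell^9\eta\le\ell^{-1/2}$.

We check that the $\tilde\pi$-walk from $(s,x)$ is central at every stage. By \eqref{small}, each of its steps is a $p$-step which is overruled with conditional probability at most $C\ell\eta$. Except with probability $(C\ell^9\eta)^{20}\le T^{-5}$, fewer than $20$ of the first $2h_J$ steps are overruled. Each overruled step has length $O_\prec(1)$, and Proposition \ref{heat}(a) applies to the stretches between them. So at time $s_i$ the walk is within $\ell+O_\prec(\sqrt{h_{i-1}})$ of $y$, and it is central.

By the Markov property, the walk avoids $\Sigma$ in all $J$ stages with probability at most $\ell^{-J/2}+2T^{-5}\le T^{-2}$.\qed

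\subsection{The nonlinear current in one dimension}
Let $d=1$, and define
\[
j_t(z;E)=\sum_{y>z}\big(f_t(y,E)-Ep_t(y)\big)=-\sum_{y\le z}\big(f_t(y,E)-Ep_t(y)\big).
\]
Summation by parts gives
\begin{equation}\label{parts}
E_t(\pi_t-p_t)g=\sum_zj_t(z;E_t)\nabla g(z).
\end{equation}
The function $j_t$ and its first derivatives vanish at $E=0$. By (iv) and the two formulas for $j_t$, its second derivative in $E(x),E(x')$ is $O(e^{-c_0(|x-z|+|x'-z|)/2})$. Hence
\begin{equation}\label{jlip}
|j_t(z;E)-j_t(z;E')|\le C\big(\bar E(z)+\bar E'(z)\big)\,\overline{|E-E'|}(z).
\end{equation}
For $0\le u\le T^{-1/10}$, the weighted current in local equilibrium is
\[
\Psi_t(z,u)=\sigma_{t+1}(z)\,j_t(z;u\rho^*),\qquad\rho^*(x)=\min\{\rho_t(x),T^{1/20}\}\,\one_{|x-z-\frac12|\le\log^2T}.
\]
The cutoffs only ensure that $u\rho^*\in B_M$.

\begin{lemma}\label{cancel}
Simultaneously for all $t\le T$, all such $u$, and all intervals $I$ in the box with $|I|\le T$,
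\[
\sum_{z\in I}\partial_u\Psi_t(z,u)\prec(u+T^{-20})|I|^{1/2}.
\]
\end{lemma}

\begin{proof}
The function $\partial_u\Psi$ has Lipschitz constant $O_\prec(1)$ in $u$. So a net of polynomial size reduces the claim to fixed $t,u,I$. Let $\Psi^m$ be defined with $\rho^m,\sigma^m$ in place of $\rho,\sigma$. The bounds on the derivatives of $j$ and Proposition \ref{llt} give
\[
\partial_u\Psi^m\prec u,\qquad\partial_u(\Psi-\Psi^m)\prec um^{-1/4}.
\]
The reflection $x\mapsto2z+1-x$ changes the sign of the current and preserves $\sigma^m(z)$. So $\EE\,\partial_u\Psi^m=0$ by (iii).

Fix $\ep'>0$. By Proposition \ref{heat}(a) and (vi), $\partial_u\Psi^m_t(z,u)$ agrees w.o.p., up to a negligible error, with a function of polynomially many spins within spatial distance $T^{\ep'}\sqrt m$ of $z$. Split $I$ into progressions of step $5T^{\ep'}\sqrt m$. Along each of them the terms decouple by \eqref{mix}, and Hoeffding's inequality applies. As $\ep'$ is arbitrary,
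\[
\sum_{z\in I}\partial_u(\Psi^{2m}-\Psi^m)\prec um^{-1/4}\big(|I|\sqrt m\big)^{1/2}=u|I|^{1/2}.
\]
The same bound holds for $\partial_u\Psi^1$. Sum over dyadic $m\le T^2$. The remainder is $O_\prec(u|I|T^{-1/2})$.
\end{proof}

\subsection{Proof of Proposition \ref{kernel}}
Let $\Lambda=1+\max_t(b+t-s)^{d/2}\|w_t\|_\infty$, and use \eqref{duh} with $\tilde\pi$ in place of $\pi$. By Proposition \ref{heat}, the linear term is at most $\ell^C(b+t-s)^{-d/2}$. With $n=t-q$, the same proposition and \eqref{small} give
\[
|S_q|\le\ell^C\eta\,n^{-1/2}\min\{\|w_q\|_\infty,n^{-d/2}\}\le\ell^C\eta\,n^{-1/2}\Lambda\,(b+t-s)^{-d/2}.
\]
For $d\ge2$, summing over $q$ gives $\Lambda\le\ell^C+\ell^CT^{-1/4}\Lambda$, and we are done.

Let $d=1$. The times $q$ within $T^{1-4a}$ of $s$ or $t$ contribute at most $\ell^CT^{-a}\Lambda(b+t-s)^{-1/2}$. For the other times, put $H=L^4$ and $W=\max_{q-H\le q'\le q}\|w_{q'}\|_\infty$. We shall prove
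\begin{equation}\label{gain}
|S_q|\le\ell^CWn^{-1}L^{-1/2}.
\end{equation}
Here $W\le C\Lambda T^{2a}(b+t-s)^{-1/2}$ and $n\ge T^{1-4a}$. Since $T^{6a}L^{-1/2}\le T^{-a}$, we then get $\Lambda\le\ell^C+\ell^CT^{-a}\Lambda$, which finishes the proof.

\smallskip\noindent\emph{Local equilibrium.}
Apply \eqref{duh} and \eqref{llt1} on $[q-H,q]$. Since $\eta\sqrt H\le1/L$ and $H^{-1/4}=L/\sqrt H=1/L$, on each interval $Q$ of the tiling we have
\begin{equation}\label{weq}
w_q=w_Q\,\rho_q+O(\ell^CW/L),
\end{equation}
with a constant $0\le w_Q\le CW$. For the energy, fix $x_Q\in Q$ and put
\[
u_Q=(G_H*E_{q-H})(x_Q),\qquad e_Q=T^{-10}+\max_{3Q}|E_q-u_Q\rho_q|.
\]
Let $Q'$ be the neighbourhood of $Q$ of radius $\ell\sqrt H$. Let $m_Q$ be the mass of $E_{q-H}$ in $Q'$, and let $m_Q^*$ be the sum of $\bar E$ over $[q-H,q)\times Q'$. Since $|f_t(y,E)-Ep_t(y)|\le C\bar E(y)^2$, formulas \eqref{duh} and \eqref{llt1} give
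\[
e_Q\le\ell^CL^{-3}m_Q+C(m_Q^*)^2+2T^{-10}.
\]
By conservation, $\sum_QLm_Q\le C\ell L^2$ and $\sum_QLm^*_Q\le C\ell L^6$. Use $\min\{(m_Q^*)^2,\eta\}\le\sqrt\eta\,m^*_Q$ and $\sqrt\eta L^7\le1$. Summing over the at most $T$ intervals which matter for $S_q$, we get
\begin{equation}\label{sums}
\sum_QL\min\{e_Q,\eta\}\le\ell^C/L,\qquad\sum_QLu_Q\le C.
\end{equation}

\noindent\emph{One interval.}
Let $g=P_{q+1,t}(\cdot,y)$, so that $|\nabla g|\le\ell/n$. Let $S_Q$ be the part of $S_q=\sum_xw_q(x)((\tilde\pi_q-p_q)g)(x)$ with $x\in Q$. By \eqref{sums}, \eqref{gain} follows from
\begin{equation}\label{cell}
|S_Q|\le\ell^CLWn^{-1}\big(u_QL^{-1/2}+\min\{e_Q,\eta\}\big).
\end{equation}
By \eqref{small}, $|S_Q|\le\ell^CLWn^{-1}\min\{\eta,u_Q+e_Q\}$. This gives \eqref{cell} unless $e_Q<\min\{\eta,u_Q\}$, which we now assume.

Suppose first that $\max_{3Q}E_q\ge\ell\eta$. As $\rho\le\sqrt\ell$, we have $u_Q\ge\sqrt\ell\,\eta/2$. By \eqref{avg}, for every $x\in Q$,
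\[
\sum_{|x'-x|\le\ell}E_q(x')\ge\ell u_Q-3\ell\eta\ge\eta.
\]
So $\{q\}\times Q\subset\Gamma$, and $S_Q=0$.

Otherwise $\tilde\pi_q=\pi_q$ on all of $Q$, and $u_Q\le C\ell\eta$ by \eqref{avg}. By \eqref{weq} we may replace $w_q$ by $(w_Q/u_Q)E_q$ in $S_Q$, at a cost $\ell^CLWn^{-1}(u_Q/L+e_Q)$. The current generated by the sites of $Q$ differs from $\one_Qj_q$ only near the ends of $Q$. So, as in \eqref{parts},
\[
\sum_{x\in Q}E_q(x)\big((\pi_q-p_q)g\big)(x)=\sum_{z\in Q}j_q(z;E_q)\nabla g(z)+O(\ell^Cu_Q^2/n).
\]
By \eqref{jlip}, $j_q(z;E_q)=j_q(z;u_Q\rho^*)+O(\ell^Cu_Qe_Q)$. By \eqref{llt2}, $\nabla g=\theta_Q\sigma_{q+1}+O(\ell n^{-5/4})$ on $Q$, with a constant $|\theta_Q|\le\ell/n$. Finally, Lemma \ref{cancel} integrated in $u$ gives $|\sum_{z\in Q}\Psi_q(z,u_Q)|\le\ell u_Q^2\sqrt L$. So the last display is $O(\ell^CLn^{-1}u_Q(u_QL^{-1/2}+e_Q))$. Multiplying by $w_Q/u_Q$ proves \eqref{cell}.\qed

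\section{Proof of the Main Results}

\subsection*{Proof of Theorem \ref{main}}
We show that the left side of \eqref{result} at time $T$ is $O_\prec(T^{-d/2-\gamma})$, simultaneously for all $|x|\le T^A$ and $E_0\in B_M$. Then the last time at which \eqref{result} fails has finite moments of all orders.

We may take $A\ge2$. By (iv), two solutions satisfy
\[
|E_T-E'_T|(y)\le C^T\sum_xe^{-c_0|x-y|/2}|E_0-E_0'|(x).
\]
So removing the initial energy outside $|x|\le T^{A+1}$ has a negligible effect in $|x|\le T^A$, and we are in the setting of Section 5. As $A$ was arbitrary there, Proposition \ref{decay} gives $\|E_q\|_\infty\prec(1+q)^{-d/2}$ for all $q\le T$. By \eqref{llt1},
\[
E_0P_{0,T}=\rho_T\,(G_T*E_0)+O_\prec(T^{-d/2-\gamma}).
\]
It remains to bound the terms $S_q$ in \eqref{duh}, with $w=E$, $s=0$ and $t=T$. Write $n=T-q$.

For $d\ge2$, Lemma \ref{flow} and Proposition \ref{heat} give
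\[
S_q\prec(1+q)^{-d/2}n^{-1/2}\min\{(1+q)^{-d/2},n^{-d/2}\}\le CT^{-d/2}(1+q)^{-d/2}n^{-1/2}.
\]
The sum over $q$ is $O_\prec(T^{-(d+1)/2})$, as required.

Let $d=1$. The same bound shows that the times $q\le T^{1/4}$ contribute $O_\prec(T^{-3/4})$. For the later times we improve a local equilibrium estimate by iteration. Fix a small $\delta>0$ and put $u_q=G_H*E_{q-H}$, with $H=q^{1-2\delta}$. Then
\[
\|u_q\|_1\le C,\quad\|u_q\|_\infty\prec q^{-1/2},\quad\|\nabla u_q\|_1\le Cq^{-1/2+\delta},\quad\|\nabla u_q\|_\infty\prec q^{-1+\delta}.
\]
Let $\CK(\alpha)$ be the statement that $E_T-\rho_Tu_T\prec T^{-1/2-\alpha}$, simultaneously in the box and in $E_0$, for every $A$. It holds for $\alpha=0$.

Assume $\CK(\alpha)$ with $\alpha\le1/4$, and let $q\ge T^{1/4}$. By \eqref{parts},
\[
S_q=\sum_zj_q(z;E_q)\nabla P_{q+1,T}(z,y).
\]
Only an interval $I$ of length $O_\prec(\sqrt n)$ matters. On it, $\bar E_q$ and $u_q$ have mass $O_\prec(m)$, where $m=\min\{1,\sqrt{n/q}\}$. By \eqref{jlip} and \eqref{llt2},
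\[
S_q=\rho_T(y)\sum_{z\in I}\Psi_q(z,u_q(z))\nabla G_n(z,y)+O_\prec\big(mq^{-1/2-\alpha}n^{-1}+mq^{-1/2}n^{-5/4}\big).
\]
Let $I'\subset I$ be an interval. Suppose that $\{z\in I':u_q(z)>v\}$ has $N(v)$ components and $N'(v)$ points. Then $\int N\le\|\nabla u_q\|_1$ and $\int N'\prec m$. Lemma \ref{cancel} and the Schwarz inequality give
\begin{align*}
\sum_{z\in I'}\Psi_q(z,u_q(z))&=\int_0^{\|u_q\|_\infty}\sum_{z\in I':\,u_q(z)>v}\partial_v\Psi_q(z,v)\,dv\\
&\prec q^{-1/2}\int\sqrt{NN'}\,dv\prec q^{-3/4+\delta/2}\sqrt m.
\end{align*}
The supremum and the total variation of $\nabla G_n(\cdot,y)$ are $O(1/n)$. Sum by parts, and treat $q\le T/2$ and $q>T/2$ separately. With $\tau=\min\{q,n\}$, the result in both cases is
\begin{equation}\label{Sq}
S_q\prec T^{-1}\big(q^{-\alpha}\tau^{-1/2}+T^{\delta/2}\tau^{-3/4}\big).
\end{equation}

Now apply \eqref{duh} on $[T-H,T]$, with $H=T^{1-2\delta}$. By \eqref{llt1}, the linear term is $\rho_Tu_T+O_\prec(T^{-1/2}H^{-1/4})$. With \eqref{Sq} we obtain
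\[
E_T-\rho_Tu_T\prec T^{-1/2-\alpha-\delta}+T^{-3/4+\delta/2}.
\]
So $\CK(\alpha)$ implies $\CK(\min\{\alpha+\delta,\frac14-\frac\delta2\})$, and finitely many steps give $\CK(\frac14-\frac\delta2)$. Summing \eqref{Sq} over all $q\ge T^{1/4}$ then gives $O_\prec(T^{-3/4+\delta/2})$. As $\delta$ is arbitrary, \eqref{result} follows.\qed

\subsection*{Proof of Corollary \ref{weak}}
Apply \eqref{avg} to the cubes of side $t^{1/4}$ in $|x|\le t$, and use the Borel--Cantelli lemma. Almost surely, the averages of $\rho_t$ over these cubes tend to $1$ uniformly. By the moment bounds, $\rho_t(x)\le C(\omega)(1+t+|x|)$. Hence $\rho_tG_t$, rescaled by $\sqrt t$, converges weakly to $G_1$.

Fix $K$. Uniformly on $|x|\le K\sqrt t$, we have $G_t*E_0=\|E_0\|_1G_t+o(t^{-d/2})$. So by \eqref{result}, the $\ell^1$ distance between $E_t$ and $\|E_0\|_1\rho_tG_t$ on this ball tends to $0$. By conservation, the limiting mass of $E_t$ outside the ball is $\|E_0\|_1\int_{|x|>K}G_1$. Letting $K\to\infty$ proves the first limit, and the second follows from it.\qed

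\subsection*{Proof of Corollary \ref{det}}
We use two facts from \cite[Section 2.2 and Appendix]{BK}. First, the $\theta$-dynamics with its SRB measure is the image of the time shift on a spin field satisfying \eqref{mix}. Second, under this coding, a $C^2$ function of $\theta_t$ whose derivatives decay exponentially away from $x$ is within $Ce^{-cr}$ of a function of the spins at distance at most $r$ from $(t,x)$. This gives (vi) for $f_t(y,E)=F(y,E,\theta_t)$.

The SRB measure is a limit of iterates of Lebesgue measure in periodic boxes, so it inherits the symmetries of the dynamics. This gives (iii), and Theorem \ref{main} applies. If $g$ is not invertible, $\rho$ is defined on the natural extension. By Proposition \ref{llt}, one may replace $\rho_t$ by $\rho^t_t$, which is a function of $\theta_0$.\qed

\section{Appendix: Optimality}

\subsection{The exponent for $d\ge2$}
Let $f_t(E)=Ep_t$, and suppose that $v=\sum_xx\,p_0(0,x)$ is nonzero with positive probability. The solution started from $\delta_0$ at time $0$ is also the solution started from $p_0(0,\cdot)$ at time $1$. The two approximations which \eqref{result} gives for it differ by
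\[
\rho_t(x)\big(v\cdot\nabla G_t(x)+O(t^{-d/2-1})\big).
\]
By \eqref{avg}, this is of order $t^{-(d+1)/2}$ at some $|x|\le\sqrt t$ when $v\ne0$. So no exponent larger than $1/2$ is possible.

\subsection{The exponent for $d=1$}
Take linear dynamics with i.i.d.\ elliptic rows, jumps in $\{-1,0,1\}$, and a symmetric law with nonzero local drift. Put $Z_t=\sum_x\rho_t(x)G_t(x)-1$, and suppose that the theorem holds with an exponent $\gamma'$. Summing \eqref{result} over $|x|\le t^{1/2+\ep}$ gives $Z_t\prec t^{-\gamma'}$. Hence $\EE Z_t^2\le t^{-2\gamma'+o(1)}$.

For $0\le s<t$, independence and $\EE\rho=1$ give
\[
\EE\big(Z_t\mid p_s(x,\cdot)\big)-\EE Z_t=\sum_y\big(p_s(x,y)-\bar p(y-x)\big)\,(\bar p^{*(t-s-1)}*G_t)(y).
\]
These are orthogonal projections of $Z_t$ onto mutually orthogonal subspaces. For $\sqrt t\le x\le2\sqrt t$, each has variance at least $ct^{-2}$. So $\EE Z_t^2\ge ct^{-1/2}$, and $\gamma'\le1/4$. This is the fluctuation scale found for the quenched mean in \cite{BRS}.

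\subsection{Ellipticity}
In \eqref{example}, let $c_{xy}=c(E(x))\in[0,\frac1{2d})$, with $c(0)>0$ and $c(1)=0$. The linearization is a nonrandom aperiodic walk, but $E=\delta_0$ is a fixed point.

Alternatively, take linear dynamics whose rows are independent point masses, each placed uniformly on the site and its neighbours. The mean kernel is aperiodic, but energy placed at one site stays at a single site forever.

\subsection{Symmetry and locality for $d=1$}
Put $V(x)=\exp\sum_{y\le x}E(y)$ and
\[
f(x,E)=\log\frac{V(x-1)+V(x)+V(x+1)}{V(x-2)+V(x-1)+V(x)}.
\]
This is a smooth function of $E(x-1),E(x),E(x+1)$. It satisfies all our assumptions except reflection symmetry. The function $V$ evolves by averaging over three sites, which is a discrete Cole--Hopf transformation. So the rescaled distribution function of the energy tends to $\log(1+(e^{\|E_0\|_1}-1)\Phi)$, where $\Phi$ is a Gaussian distribution function. This profile is not Gaussian for any $E_0\ne0$.

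Now let a single fair spin choose, once and for all, between this map and its mirror image. Then (iii) holds and $p$ is nonrandom. Only the last part of (vi) fails, and the limit is still not Gaussian.

\end{document}
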